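\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Generic Torelli for Calabi--Yau threefolds]{Generic Torelli for complete intersection Calabi--Yau threefolds}
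\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the generic Torelli theorem for Calabi--Yau threefolds that are complete intersections in projective space. The quintic is due to Voisin; we settle the multidegrees $(2,4)$, $(3,3)$, $(2,2,3)$ and $(2,2,2,2)$. We show that a very general Tyurin degeneration can be recognized from its limit mixed Hodge structure, and we recover its components from the variation of that structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The period map of a complete family of Calabi--Yau threefolds is an immersion on moduli, and the generic Torelli problem asks whether it has degree one onto its image. For most hypersurfaces the corresponding problem was solved by Donagi \cite{Do}, who rebuilt the Jacobian ring from the infinitesimal variation of Hodge structure. His construction produces no new graded pieces when the canonical bundle is trivial. Voisin treated the quintic threefold by a separate analysis \cite{V99}, and later the Calabi--Yau hypersurfaces of large degree \cite{V22}.

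The quintic is one of five families of Calabi--Yau complete intersections of dimension three. They are listed below, with $H$ the hyperplane class. The last column is explained in Section \ref{sec:Tyurin}.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c|l}
\text{multidegree}& d=H^3& c=c_2\cdot H& n=h^0(H)&\text{types }(\delta;s_0,s_1)\\ \hline
(5)&5&50&5&(4;1,4),\ (6;2,3)\\
(2,4)&8&56&6&(6;1,3),\ (4;1,1),\ (8;2,2)\\
(3,3)&9&54&6&(6;1,2)\\
(2,2,3)&12&60&7&(6;1,1),\ (8;1,2)\\
(2,2,2,2)&16&64&8&(8;1,1)
\end{array}
\end{equation}
Our goal is the following theorem. A Calabi--Yau threefold means a smooth complex projective threefold with $K\sim0$ and $H^1(\Oo)=0$.

\begin{thm}\label{thm:main}
Let $X$ be a general member of one of the five families. Let $X'$ be a Calabi--Yau threefold such that $H^2(X',\Z)$ is generated by an ample class with the same invariants $d$ and $c$. If $H^3(X,\Z)$ and $H^3(X',\Z)/\mathrm{torsion}$ are isomorphic as polarized Hodge structures, then $X\cong X'$.

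In particular, the period map of each of the five families has degree one onto its image.
\end{thm}

Note that $X'$ is not assumed to be a complete intersection or a deformation of $X$.

The proof takes place at the boundary of moduli. We degenerate $X$ to the union of two Fano threefolds meeting along a K3 surface. These degenerations are described in Section \ref{sec:Tyurin}. If the theorem failed, a second family $X'_t$ would have the same periods, and at the outset nothing is known about its limit. Controlling this limit is the main step, and it is done in Section \ref{sec:limit}. The minimal model program gives a limit containing a K3 surface of Picard number one, and this surface is restrictive enough to determine the graded ring of the limit. It follows that $X'_t$ is again a degeneration of the same kind (Theorem \ref{thm:limit}).

In Section \ref{sec:components} we recover the two Fano threefolds, the K3 surface and a curve on it from the variation of the limit mixed Hodge structure. Section \ref{sec:Torelli} compares the two families near their common limit.

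Terasoma \cite{Te} and Konno \cite{Kon} extended the infinitesimal method to complete intersections under numerical hypotheses. To our knowledge the four families of codimension at least two in \eqref{eq:table} were open. Computing the degree of a period map at the boundary goes back to Friedman \cite{Fr} and Friedman--Smith \cite{FS}. For Calabi--Yau threefolds with one or two moduli it was used in \cite{Us,HK,CD}. The degenerations used here are those of \cite{KN,Ty}, and filtering a section ring by a log canonical place is a standard device, see \cite{ABB}. In Section \ref{ss:index1} we use the cubic form of a Fano--K3 pair \cite{DM,Ma}. The technique of recovering geometry from the dependence of this form on the K3 surface is due to Aguilar, Green and Griffiths \cite[\S4.5]{AGG}. The argument with $2$-forms in Section \ref{ss:curve} is close to one of Hurtubise \cite{Hur}.

\section{Tyurin degenerations}\label{sec:Tyurin}

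\subsection{Definitions}\label{ss:defs}
We write MHS for mixed Hodge structure and $\Theta$ for the tangent sheaf. A very general point is one outside a countable union of locally closed complex submanifolds of positive codimension.

We use the following facts about a K3 surface $S$ with $\Pic S=\Z h$ and $\delta=h^2$, see \cite{Huy}. It has no $(-2)$-curves, and every nonconstant morphism from $S$ to a projective variety is finite. It has no nontrivial automorphism unless $\delta=2$, when the only one is the involution of the double plane. If $\delta=4,6,8$, the ring $R(S)=\bigoplus H^0(kh)$ is a complete intersection of multidegree $(4)$, $(2,3)$, $(2,2,2)$ respectively. In these three degrees, any polarized K3 surface is determined by its primitive integral Hodge structure, because the only isometries of the discriminant form are $\pm1$.

Fix a type $(\delta;s_0,s_1)$ from \eqref{eq:table}. We allow $s_0$ and $s_1$ to be exchanged. The first type in each row is called \emph{principal}. Let $r$ be the number of equations of the K3 surface of degree $\delta$. Take variables $x=(x_1,\dots,x_{r+3})$ of degree one and $u,v$ of degrees $s_0,s_1$.

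\begin{defn}
A \emph{datum} is a pair $p=(G,P)$. Here $G=(G_1,\dots,G_r)$ consists of weighted forms in $x,u,v$ with the degrees of the equations of the K3 surface, and $P$ is a weighted form of degree $s_0+s_1$. We require that $S=\{G=u=v=0\}$ be a smooth K3 surface and that $P|_S\neq0$. Put
\[
X_{p,\tau}=\{G=0,\ uv=\tau P\}\subset\Pp(1^{r+3},s_0,s_1),
\]
\[
Z_0=\{G=v=0\},\qquad Z_1=\{G=u=0\},\qquad C=S\cap\{P=0\}.
\]
The datum is \emph{smooth} if $Z_0$, $Z_1$ and $C$ are smooth. The space of data is denoted by $\cP$.
\end{defn}

The surface $S$ is an ample anticanonical divisor in $Z_i$ with normal bundle $s_ih$, so $Z_i$ has isolated singularities. A general datum is smooth. If $s_i=1$, then $Z_i$ is a Fano threefold of index one and multidegree $(4)$, $(2,3)$ or $(2,2,2)$. If $s_i>1$ and $Z_i$ is smooth, then $Z_i$ misses the vertex of its weighted projective space, and the variable of degree $s_i$ can be eliminated. For $(\delta,s_i)=(4,4),(6,3),(6,2),(8,2)$ this gives $\Pp^3$, a quadric, a cubic and an intersection of two quadrics. In the same way, for smooth $p$ of principal type, $X_{p,\tau}$ is a complete intersection of the multidegree in its row.

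Blow up the ideal $(u,P)$ in a neighborhood of $S$. The two charts are
\begin{equation}\label{eq:charts}
\{u=Pu',\ u'v=\tau\}\qquad\text{and}\qquad\{P=uz,\ v=\tau z\}.
\end{equation}
The fibres with $\tau\ne0$ are unchanged. The fibre at $\tau=0$ becomes $Y_0\cup Y_1$, where $Y_0=\Bl_CZ_0$ and $Y_1=Z_1$ cross normally along $S$. If $p$ is smooth, this is a semistable degeneration with trivial canonical bundle.

\subsection{The limit mixed Hodge structure}
Let $p$ be smooth and put $\Lambda=H^3(X_{p,\tau},\Z)$, with intersection form $\langle\,,\rangle$. Let $T=h^\perp\subset H^2(S,\Z)$, so that $T^*=H^2(S,\Z)/\Z h$. The retraction onto the central fibre \cite{Cl} has circle fibres over $S$, and $H^1(S)=H^3(S)=0$. Its Leray sequence and the Mayer--Vietoris sequence give
\begin{gather}
0\to W_3=H^3(Y_0\cup Y_1,\Z)\to\Lambda\to T\to0,\label{eq:W3}\\
0\to W_2=T^*\to W_3\to H^3(Z_0,\Z)\oplus H^3(Z_1,\Z)\oplus H^1(C,\Z)\to0.\label{eq:W2}
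\end{gather}
Up to Tate twists, these sequences describe the weight filtration of the limit MHS. The monodromy is $1+N$, where $N$ is, up to sign, the composite $\Lambda\to T\to T^*\to\Lambda$. Since $T$ has a unimodular summand and $W_2$ is saturated,
\begin{equation}\label{eq:prim}
N\text{ is not divisible in }\operatorname{End}(\Lambda).
\end{equation}
The preimage of $H^3(Z_i)$ in $W_3$ is $H^3(Z_i,S)$, which is dual to $H^3(Z_i\setminus S)$. By Poincar\'e duality, $H_3(Z_i\setminus S)$ and $H_3(Y_i\setminus S)$ inject into $H_3(X_{p,\tau})$.

The limit Hodge filtration $F^\bullet$ is well defined up to $\exp(\C N)$. A \emph{limit isomorphism} between two smooth data is an isometry of the lattices $\Lambda$ that commutes with $N$ and matches the filtrations up to $\exp(\C N)$.

\subsection{Infinitesimal Torelli at the boundary}
Let $\Omega$ be a generator of the relative canonical bundle. At $\tau=0$ it spans $F^3$. It restricts on $Y_i$ to a form with a simple pole along $S$, whose residue is a symplectic form $\pm\omega$.

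We recall infinitesimal Torelli for a smooth anticanonical pair $(Y,S)$, see \cite[Prop.~2.5]{AGG}. The derivative of the class of $\Omega$ is the contraction isomorphism $H^1(\Theta_Y(-\log S))\cong H^1(\Omega^2_Y(\log S))$. On the deformations that fix $S$ it becomes
\begin{equation}\label{eq:contraction}
H^1(\Theta_Y(-S))\cong H^{2,1}(Y).
\end{equation}

\begin{lem}\label{lem:span}
At a smooth datum, $\Omega$ and its derivatives along $\cP$ span $F^2(\Lambda_\C/W_2)$.
\end{lem}

\begin{proof}
Varying $S$ gives the part in $\Gr^W_4$. Now fix $S$, and let $\Pp$ be the ambient weighted projective space of $Z_i$. The Euler sequence gives $H^1(\Theta_\Pp|_{Z_i}(-S))=0$. So the variations of $G$ map onto $H^1(\Theta_{Z_i}(-S))\cong H^{2,1}(Z_i)$, independently for $i=0,1$.

Finally move $C$ along $\xi\in H^0(N_{C/S})$. Take a $2$-chain $\Gamma\subset S$ with boundary in $C$. The circle bundle over $\Gamma$, collapsed over $\partial\Gamma$, is a $3$-cycle in $Y_0\setminus S$ with period $2\pi i\int_\Gamma\omega$. Hence, up to a universal nonzero constant,
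\begin{equation}\label{eq:curvederiv}
\nabla_\xi\Omega=(\xi\lrcorner\,\omega)|_C\in H^0(K_C).
\end{equation}
These classes fill $H^0(K_C)$.
\end{proof}

\begin{cor}\label{cor:generic}
Let $p$ be very general.
\begin{enumerate}
\item[(a)] A rational sub-MHS $K$ of the limit with $NK\subset K$ and $K\cap W_2=0$ is zero.
\item[(b)] Every limit automorphism of $p$ has the form $\pm(1+kN)$ with $k\in\Z$.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose that $\gamma\in W_3$ is rational and $\langle\Omega,\gamma\rangle=0$. As $p$ is very general, this equation holds for all nearby data. By Lemma \ref{lem:span}, $\gamma\in(F^2)^\perp=F^2$. Since $\gamma$ is real and has weights at most three, $\gamma=0$.

In (a) we have $NK=0$, so $K$ is pure of weight three with types $(2,1)$ and $(1,2)$. It is therefore orthogonal to $\Omega$, and so it is zero.

In (b), the automorphism $\psi$ acts on $T$ by a sign, which we may take to be $+1$. Then $(\psi-1)\Omega\in\C N\Omega$. For $\gamma\in W_3$, the class $(\psi^{-1}-1)\gamma\in W_3$ is orthogonal to $\Omega$, so it vanishes. Hence $\psi-1$ factors through a map $T\to W_3^\perp=T^*$. The rational endomorphism $N^{-1}(\psi-1)$ of $T$ has the very general period $\omega$ as an eigenvector, so it is a scalar. This scalar is an integer by \eqref{eq:prim}.
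\end{proof}

\begin{prop}\label{prop:local}
Let $p$ be smooth. There is a neighborhood $U$ of $(p,0)$ in $\cP\times\C$ with the following properties. The Kodaira--Spencer map is surjective at the points of $U$ with $\tau\ne0$. If some $\pm(1+kN)$ is an isomorphism between the Hodge structures of two smooth fibres over $U$, then these fibres are isomorphic.
\end{prop}

\begin{proof}
Choose $\gamma_1\in\Lambda$ with $\langle\Omega,N\gamma_1\rangle\neq0$ at $p$, and scale $\Omega$ so that this period is $1$. The periods over $W_3$ are single-valued holomorphic functions near $(p,0)$. By the nilpotent orbit theorem, $\exp(2\pi i\langle\Omega,\gamma_1\rangle)$ is $\tau$ times a unit. Let $\Psi$ be the map formed by all these functions. It takes the same value at two points related by $\pm(1+kN)$.

Write $\eta=h^{2,1}(X_{p,\tau})$. The space $F^2(\Lambda_\C/W_2)$ has dimension $\eta$. By Lemma \ref{lem:span}, $\Psi$ has rank $\eta-1$ along $\tau=0$, and hence rank $\eta$ at $(p,0)$. Where $\tau\neq0$, its differential factors through the Kodaira--Spencer map, whose target has dimension $\eta$. So $\Psi$ has constant rank near $(p,0)$, and we can choose $U$ so that its fibres are connected manifolds. For $\tau\ne0$ the Kodaira--Spencer map is then surjective and vanishes along these fibres. The family is locally trivial along them.
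\end{proof}

\section{Recognizing a Tyurin degeneration}\label{sec:limit}

In this section $X_t$ is an algebraic family of Calabi--Yau threefolds over a punctured neighborhood of $0$ in a smooth curve. We assume that $H^2(X_t,\Z)=\Z H$, with $H$ ample and $(d,c)$ as in a row of \eqref{eq:table}. We make finite base changes and shrink the curve without comment.

\begin{thm}\label{thm:limit}
Suppose that the logarithm $N$ of the monodromy on $H^3$ satisfies $N^2=0$. Suppose also that $\Gr_4^WH^3_{\lim}$ is an irreducible rational Hodge structure of rank $21$ in which the type $(3,1)$ occurs. Then
\[
X_t\cong X_{q_t,\tau_t}
\]
for a holomorphic arc $(q_t,\tau_t)$ with $\tau_0=0$, where the data $q_t$ have one of the types in the row of $(d,c)$.

If $H^3_{\lim}$ has the property in Corollary \ref{cor:generic}(a), then $q_0$ can be taken smooth.
\end{thm}

\subsection{An irreducible central fibre}
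By \cite{Fu}, see also \cite[\S1]{KLSV}, the family extends to a projective $\Q$-factorial model $\cX$ with reduced central fibre $X_0$, such that $(\cX,X_0)$ is dlt and $K_\cX\sim0$. A generator $\Omega$ of $K_\cX$ spans $F^3H^3_{\lim}$, which has type $(3,1)$.

Let $S$ be a minimal stratum of $X_0$, of codimension $j$ in $X_0$. By adjunction $S$ has canonical singularities, and the residue of $\Omega$ trivializes $K_S$. Let $S^\circ\subset S$ be a dense open set along which $X_0$ has normal crossings. The residue is a morphism of MHS
\[
H^3_{\lim}\to H^{3-j}(S^\circ)(-j),
\]
and it sends $\Omega$ to a nonzero class of type $(3,j)$. Hence $j=1$, and $\Gr^W_4$ embeds in $H^2$ of the minimal resolution of $S$. This resolution is therefore a K3 surface of Picard number one, and $S$ is smooth. Write $\Pic S=\Z h$ and $\delta=h^2$.

The dual complex of $X_0$ is thus a graph, and it is a tree because $H^1(X_t)=0$. Choose a component $Y_*$ corresponding to a leaf, and let $S$ be its double surface. Then $(Y_*,S)$ is plt and $K_{Y_*}+S\sim0$.

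\begin{lem}\label{lem:model}
Let $V$ be a normal projective threefold birational to $Y_*$ on which $\Omega$ has divisor $-S_V$, where $S_V$ is the transform of $S$. Then $S_V\cong S$, and $V$ is smooth along $S_V$. In particular $V$ is Gorenstein and canonical.
\end{lem}

\begin{proof}
The pair $(V,S_V)$ is crepant birational to $(Y_*,S)$, so it is plt and $S_V$ is normal. The different is an integral divisor with coefficients less than one, so it is zero. Thus $V$ is smooth at the generic point of every curve in $S_V$, and $S_V$ is a canonical surface with trivial canonical class. Its minimal resolution is $S$, so $S_V\cong S$.

By \cite{BCHM} there is a small modification $V'\to V$ on which $K_{V'}=-S_{V'}$ is $\Q$-Cartier and relatively ample. Its exceptional curves lie in $S_{V'}$. But $S_{V'}\to S_V$ is an isomorphism by the first paragraph. Hence $V'=V$ and $S_V$ is $\Q$-Cartier.

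Consider the index one cover of $S_V$ at one of its points. It is \'etale away from that point and has a single point over it. The preimage of $S_V$ is normal, because the covering pair is plt, so it is \'etale over the smooth surface $S_V$. The cover therefore has degree one. So $S_V$ is Cartier, and $V$ is smooth along it.
\end{proof}

Run the minimal model program for $(\cX,\epsilon(X_0-Y_*))$ over the curve. It terminates with a good minimal model \cite{HX}. The transform of $X_0-Y_*$ is then nef and is supported on a proper part of the fibre, so it is zero. Next take the relative ample model of the closure of $H$ \cite{BCHM}. We obtain a family $\cY$ with the same fibres for $t\neq0$ and with the following properties. The total space is canonical and $K_\cY\sim0$. The central fibre $Y$ is irreducible, slc and birational to $Y_*$. The class $H$ extends to an ample $\Q$-Cartier Weil divisor $\cL$.

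The sheaves $\Oo(k\cL)$ are Cohen--Macaulay \cite[Cor.~5.25]{KM}. For $k>0$ they have no higher direct images, by Kawamata--Viehweg vanishing. So the section rings of $(X_t,H)$ specialize flatly to $R(Y)=\bigoplus H^0(Y,\Oo(k\cL)|_Y)$, and
\begin{equation}\label{eq:hilbert}
\dim R(Y)_k=\frac d6k^3+\frac c{12}k\qquad(k>0).
\end{equation}

Define $\mu\colon Y^+\to Y$ as follows.
\begin{itemize}
\item If $Y$ is not normal, $Y^+$ is its normalization. The conductor is the polar divisor of $\Omega$, hence is $S$, and $Y$ is obtained by gluing $S$ to itself by an involution \cite[\S5.1]{Kol}. So $\delta=2$ and $\mu(S)=\Pp^2$.
\item If $Y$ is normal, take a dlt modification, which extracts only $S$, and let $Y^+$ be its canonical model over $Y$. Then $-S$ is $\mu$-ample, so $S$ is the exceptional locus. Its image is a point $y_0$.
\end{itemize}
Lemma \ref{lem:model} applies to $Y^+$ in both cases.

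\begin{lem}\label{lem:rho}
The Picard number of $Y^+$ is one if $Y$ is not normal, and two if $Y$ is normal.
\end{lem}

\begin{proof}
Let $D$ be a $\Q$-Cartier divisor on $Y^+$. In the normal case, subtract a multiple of $S$ so that $D|_S=0$. In both cases $D|_S$ is pulled back from $\mu(S)$. By Mayer--Vietoris, the class of $D$ comes from $H^2(Y,\Q)$. Since $b_2(X_t)=1$, after subtracting a multiple of $\cL$ we may assume that this class maps to zero in $H^2(X_t,\Q)$. Triple products are preserved, so $D\cdot\cL^2=D^2\cdot\cL=0$.

Let $A$ be the ample class $\mu^*\cL$ in the first case and $\mu^*\cL-\epsilon S$ in the second. Then $D\cdot A^2=D^2\cdot A=0$, and $D\equiv0$ by the Hodge index theorem.
\end{proof}

\subsection{Contraction to a Fano threefold}
If $Y$ is normal, write $S|_S=-s_0h$ with $s_0>0$. Let $w>0$ be the largest number such that $\mu^*\cL-wS$ is nef. Since $K_{Y^+}=-S$, the number $w$ is rational and this divisor defines a contraction $\varphi\colon Y^+\to Z$. The divisor $S$ is $\varphi$-ample. The restriction of $\mu^*\cL-wS$ to $S$ is $bh$ with $b=ws_0>0$, so $\dim Z\geq2$.

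\begin{lem}\label{lem:birational}
The threefold $Y$ is normal and $\varphi$ is birational.
\end{lem}

\begin{proof}
Suppose first that $Y$ is normal and $\dim Z=2$. A general fibre of $\varphi$ is a rational curve meeting $S$ twice. So $\delta=2$ and $Z=\Pp^2$. Put $s=s_0$, take $k$ sufficiently divisible, and filter the sections of $k\mu^*\cL$ by their order along $S$. The divisor $k\mu^*\cL-iS$ is nef and big for $0\le i<kw$, so Kawamata--Viehweg vanishing gives
\begin{equation}\label{eq:conic}
\dim R(Y)_k=h^0(\Pp^2,\Oo(kb))+\sum_{i=0}^{kb/s-1}h^0(S,ish).
\end{equation}

If $Y$ is not normal, then $Y^+$ is Fano by Lemma \ref{lem:rho}. Write $S|_S=sh$ and $\mu^*\cL|_S\equiv bh$, so that $\mu^*\cL\equiv(b/s)S$. The sequence
\[
0\to\mu_*\Oo_{Y^+}(-S)\to\Oo_Y\to\Oo_{\Pp^2}\to0
\]
and Kawamata--Viehweg vanishing give \eqref{eq:conic} again.

Now $h^0(S,ish)=i^2s^2+2$ for $i>0$. Comparing \eqref{eq:conic} with \eqref{eq:hilbert}, we find
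\[
d=\frac{2b^3}{s},\qquad c=b\Bigl(\frac{24}s+2s+18\Bigr)\geq32b .
\]
The first equation shows that the rational number $b$ is an integer, and $b\geq2$ because $d\geq5$. Since $c\le64$, we must have $b=2$ and $c=64$, hence $d=16$ and $s=1$. But then the second equation gives $c=88$.
\end{proof}

By Lemmas \ref{lem:model} and \ref{lem:rho}, $Z$ is a canonical Fano threefold of Picard number one, smooth along $S$. Let $s_1h$ be the normal bundle of $S$ in $Z$, and write $\varphi^*S=S+E$. Then $E$ is an effective exceptional Cartier divisor, $-E$ is $\varphi$-ample, and $E|_S$ is a member $C$ of $|(s_0+s_1)h|$.

\begin{lem}\label{lem:blowup}
We have $Y^+=\Bl_CZ$. The divisor $\cL$ is Cartier at every point of $Y\setminus\{y_0\}$ lying over the smooth locus of $Z$.
\end{lem}

\begin{proof}
Since $R^1\varphi_*\Oo(-E-S)=0$, the sheaf $\varphi_*\Oo(-E)$ maps onto $\Oo_S(-C)$ with kernel $\Oo_Z(-S)$. It is therefore the ideal $(\sigma,f)$ of $C$, where $\sigma$ is a local equation of $S$. The section $\sigma$ generates $\Oo(-E)$ off $S$, and $f$ generates it along $S$. So there is a birational morphism $Y^+\to\Bl_CZ$, and it is finite because $-E$ is $\varphi$-ample. The blow-up is normal, with charts $\sigma=fz$ and $f=\sigma z$. Hence this morphism is an isomorphism.

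At the points in question $Y$ is a normal hypersurface singularity. So $\cY$ is a hypersurface singularity there, smooth in codimension two. By purity for complete intersections of dimension at least three \cite[X, 3.4]{SGA2}, the index one cover of $\cL$ is \'etale. Thus $\cL$ is Cartier.
\end{proof}

The $\Q$-divisor $L=\mu^*\cL-wS$ has integral coefficients except possibly along $S$. Let $\ell$ be a fibre of $E\to C$. Then $L\cdot\ell=0$ and $S\cdot\ell=1$. The rest of $L$ is Cartier along $\ell$, by Lemmas \ref{lem:model} and \ref{lem:blowup}. So the coefficient of $S$ is an integer as well. Hence $L=\varphi^*L_Z$ for a $\Q$-Cartier Weil divisor $L_Z$ on $Z$, and $L_Z|_S=bh$ with $b$ a positive integer.

\begin{lem}\label{lem:b1}
We have $b=1$.
\end{lem}

\begin{proof}
For sufficiently divisible $k$, the divisor $k\cL$ is very ample and $kL_Z\sim(kb/s_1)S$. So $k\cL|_Y$ has a section with zero set $\mu(S\cup E)$. Lift it to a section $\sigma$ on $\cY$. Let $V_1=\{\|\sigma\|>\epsilon\}$ for a Fubini--Study metric, and let $V_0$ be a small ball around $y_0$ disjoint from $V_1$. Then $X_t\cap(V_0\cup V_1)$ is a Stein threefold. Its group $H^2_c$ with coefficients in $\Z/b$ is $H_4$, which is zero.

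For small $\epsilon$, the map $\varphi$ sends the compact set $\mathcal K=Y\setminus(V_0\cup V_1)$ into a tubular neighborhood of $S$ in $Z$. On this neighborhood $c_1(L_Z)=bh$. By Lemma \ref{lem:blowup}, $\cL$ is Cartier near $\mathcal K$. Its class modulo $b$ vanishes on $\mathcal K$, hence on a neighborhood of $\mathcal K$ in $\cY$. For small $t$ this neighborhood contains $X_t\setminus(V_0\cup V_1)$. It follows that $H=0$ in $H^2(X_t,\Z/b)$. As $H$ generates $H^2(X_t,\Z)$, we get $b=1$.
\end{proof}

\subsection{The graded ring}
We now have $\mu^*\cL=L+S/s_0$. Filter $R(Y)_k$ by the subspaces $H^0(Y^+,kL-jS)$ for $j\geq-k/s_0$. For $j\ge0$ these equal $H^0(Z,kL_Z-jS)$. The graded pieces are
\[
H^0(S,(k+s_0j)h)\quad\text{for }j<0,\qquad H^0(S,(k-s_1j)h)\quad\text{for }j\geq0.
\]
For $j<0$ this follows from Kawamata--Viehweg vanishing, since $kL-jS$ is nef and big. For $j\geq0$ it follows from $H^1(Z,D)=0$, which holds for every $\Q$-Cartier Weil divisor $D$ because $D-K_Z$ or $-D$ is ample.

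Let $u$ and $v$ generate the pieces with $(k,j)=(s_0,-1)$ and $(s_1,1)$. The associated graded ring is a domain, so
\begin{equation}\label{eq:gr}
\operatorname{gr}R(Y)\cong R(S)[u,v]/(uv-P)
\end{equation}
with $P$ nonzero of degree $s_0+s_1$. Comparing Hilbert functions gives
\[
d=\delta\Bigl(\frac1{s_0}+\frac1{s_1}\Bigr),\qquad n=\frac\delta2+2+\#\{i:s_i=1\}.
\]
If both weights are one, then $\delta=2n-8$ and $d=2\delta$. If exactly one is, and the other is $s$, then $\delta=2n-6$ and $d=\delta+\delta/s$. If neither is, then $\delta=2n-4\geq d$. The solutions are exactly the types in \eqref{eq:table}. In particular $R(S)=\C[x]/(g)$ is a complete intersection, with $g=(g_1,\dots,g_r)$.

\subsection{A normal form}
Lift the generators and relations in \eqref{eq:gr} to $R(Y)$, and then to the family. Give $u,x,v$ the orders $-1,0,1$. The relations of the section ring of $X_t$ differ from $(g,uv-P)$ by terms of positive order and by multiples of $t$. Substitute $u\mapsto t^{-a}u$ and $v\mapsto t^{a'}v$, and multiply the last relation by $t^{a-a'}$. Take $0<a'<a$ rational, with $a$ small and $a'/a$ close to one. The relations then tend to $(g,uv)$.

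Let $J\subset\C[x]^r$ be generated by the vectors $\partial g/\partial x_j$ and by $(g)\C[x]^r$. Choose graded complements $J'$ to $J$ and $I'$ to $(g)\subset\C[x]$. Consider the weighted homogeneous tuples
\begin{equation}\label{eq:slice}
\Bigl(g+A_0+\sum_{k\geq1}u^kA_k+\sum_{k\geq1}v^kB_k,\ \ uv-P'\Bigr),\qquad A_k,B_k\in J',\quad P'\in I'.
\end{equation}
They form a slice at $(g,uv)$ transverse to the orbit of the group of graded substitutions and changes of generators. By the implicit function theorem, we may take the relations of $X_t$ in this form, with all $A_k,B_k,P'$ vanishing at $t=0$.

We have $P'\not\equiv0$ because $X_t$ is irreducible. If all $A_k$ with $k\geq1$ vanished identically, the Jacobian matrix would have rank one along the $u$-axis. This is impossible, since the cone over $(X_t,H)$ is smooth away from its vertex. The same holds for the $B_k$. Rescale $u$ and $v$ by negative powers of $t$ so that $(A_k)_{k\ge1}$ and $(B_k)_{k\ge1}$ have finite nonzero limits. The last relation becomes $uv=\tau_tP_t$, with $\tau_0=0$ and $0\neq P_0\in I'$. This proves the first assertion of Theorem \ref{thm:limit}.

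From now on $Z_0,Z_1,C$ refer to the resulting datum $q_0$, and $A_k$ denotes the limit coefficient.

\begin{lem}\label{lem:rational}
The threefolds $Z_0$ and $Z_1$ have rational singularities.
\end{lem}

\begin{proof}
The threefold $Z_0$ is a cyclic quotient of
\[
\hat Z=\Bigl\{g+\sum_{k\geq1}u^{s_0k}A_k=0\Bigr\}\subset\Pp^{r+3}.
\]
This is a normal Gorenstein Fano threefold with isolated singularities and $-K=\Oo(1)$. By Ishii's theorem \cite{Is}, such a threefold with a non-rational singular point is a projective cone over a normal K3 surface or an abelian surface. In that case the rulings are lines, and the ideal of $\hat Z$ is generated by $g(x-ue)$ for some vector $e$.

The coefficient of $u$ in the equations would then be $-\partial_eg$ modulo $(g)$. It lies in $J\cap J'=0$. Since $S$ is not a cone, $e=0$. But then all the $A_k$ lie in $J\cap J'=0$, a contradiction. The proof for $Z_1$ is the same.
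\end{proof}

\subsection{Smoothness of the limit}
We prove the second assertion of Theorem \ref{thm:limit}. Use the model \eqref{eq:charts}, with central fibre $X_0=Y_0\cup Y_1$. The compact set $\Sigma=\Sing Y_0\cup\Sing Y_1$ is disjoint from $S$. Let $\cN$ be a small regular neighborhood of $\Sigma$ in the total space, with boundary transverse to $X_0$. Put
\[
K=\ker\bigl(H^3(X_t,\Q)\to H^3(X_t\setminus\cN,\Q)\bigr).
\]
The target is the cohomology of the nearby cycles on $X_0\setminus\Sigma$. So $K$ is a sub-MHS of $H^3_{\lim}$ stable under $N$ \cite{Sa}.

The image of $H^2(Y_i\setminus\Sigma)$ in $H^2(S)$ equals the image of $H^2$ of a resolution of $Y_i$. By Lemma \ref{lem:rational} that resolution has $h^{2,0}=0$, so the image is $\Q h$. Mayer--Vietoris and $H^1(S)=0$ now give injections
\[
T_\Q\hookrightarrow H^3(X_0\setminus\Sigma,\Q)\hookrightarrow H^3(X_t\setminus\cN,\Q).
\]
The composite factors through $W_2H^3_{\lim}$, which also has rank $21$. Hence $K\cap W_2=0$, and $K=0$ by hypothesis.

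Thus every $3$-cycle in $X_t\cap\cN$ is rationally homologous to zero in $X_t$. The same holds for every smooth fibre $X_{q',\tau}$ with $(q',\tau)$ near $(q_0,0)$, because these fibres form a connected family. Take $q'$ smooth, with components $Y_i'$ and $Z_i'$, and take $\tau$ small. Recall that $H_3(Y_i'\setminus S')$ and $H_3(Z'_i\setminus S')$ inject into $H_3(X_{q',\tau})$.

Suppose that $Z_i$ has a singular point, and let $M\subset Z_i'\cap\cN$ be its Milnor fibre. Then $b_3(M)>0$. For a complete intersection singularity this is the positivity of the Milnor number. At a vertex of weight $s_i>1$, the space $M$ is a free cyclic quotient of a bouquet of $3$-spheres, so $b_1=b_2=0$ and $\chi(M)<1$. Moreover, $M$ is the intersection of the smooth affine threefold $Z_i'\setminus S'$ with a ball. By Morse theory $H_3(M)$ injects into $H_3(Z_i'\setminus S')$. This is a contradiction.

Suppose that $C$ is singular at $y$. The variety of pairs consisting of a member of $|(s_0+s_1)h|$ and one of its singular points is irreducible. Its general point is a curve with a single node, and this curve is irreducible because $\Pic S=\Z h$. So we can choose $q'$ such that $C'$ has a non-separating vanishing cycle near $y$. In the chart $P=uz$ it gives a $3$-sphere in $Y_0'\cap\cN$. The class of this sphere has nonzero second component in $H_3(Y_0')=H_3(Z_0')\oplus H_1(C')$. This is again a contradiction. Hence $q_0$ is smooth, and Theorem \ref{thm:limit} is proved.\qed

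\section{Torelli theorems for the components}\label{sec:components}

\subsection{Fano threefolds of index one}\label{ss:index1}
Let $Z$ be a smooth threefold of multidegree $(4)$, $(2,3)$ or $(2,2,2)$. We have $H^{2,1}(Z)=H^1(\Theta_Z\otimes K_Z)$. A section $\sigma\in H^0(-K_Z)$ defines a cubic form $c_\sigma$ on this space, by Serre duality with the product
\begin{equation}\label{eq:cubic}
\Sym^3H^1(\Theta_Z\otimes K_Z)\to H^3(K_Z^{\otimes2}).
\end{equation}

\begin{lem}\label{lem:cinj}
The linear map $\sigma\mapsto c_\sigma$ is injective.
\end{lem}

\begin{proof}
We show that \eqref{eq:cubic} is surjective. Let $\mathcal E=\bigoplus\Oo(e_j)$ be the normal bundle of $Z$, and let $\Theta_\Pp$ be the ambient tangent bundle restricted to $Z$. Since $e_j\geq2$, the map $\Sym^3H^0(\mathcal E(-1))\to H^0((\Sym^3\mathcal E)(-3))$ is surjective. Consider the exact sequence
\[
0\to\wedge^3\Theta_Z\to\wedge^3\Theta_\Pp\to\wedge^2\Theta_\Pp\otimes\mathcal E\to\Theta_\Pp\otimes\Sym^2\mathcal E\to\Sym^3\mathcal E\to0,
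\]
twisted by $\Oo(-3)$. Its iterated connecting map is compatible with \eqref{eq:cubic}. It is surjective provided that
\[
H^1(\Theta_\Pp(e_i+e_j-3))=H^1(\Omega^2_\Pp(2-e_j))=H^0(\Omega^3_\Pp(2))=0
\]
on $Z$, where the last two groups arise by Serre duality. These vanishings follow from the exterior powers of the Euler sequence and from $H^1(\Oo_Z(k))=H^2(\Oo_Z(k))=0$.
\end{proof}

\begin{prop}\label{prop:index1}
Let $Z,Z'$ have the same multidegree as above, and let $S,S'$ be smooth hyperplane sections. Suppose that a holomorphic map of germs $\Def(Z,S)\to\Def(Z',S')$ identifies the integral variations of MHS on $H^3(Z\setminus S)$ and $H^3(Z'\setminus S')$, with their graded polarizations. Then $(Z,S)\cong(Z',S')$.
\end{prop}

\begin{proof}
Let $\sigma$ be the equation of $S$. The tangent directions in which the period of $S$ is stationary form the space $H^1(\Theta_Z(-S))$. By \eqref{eq:contraction}, the derivative of $\Omega$ identifies this space with $H^{2,1}(Z)$. Its map to $H^1(\Theta_Z)$ is multiplication by $\sigma$. So the derivative of the period of $Z$ in these directions is the cubic form $c_\sigma$, up to a nonzero scalar. Thus the variation determines $[c_\sigma]$.

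Now fix $Z$ and move $S$. The Hodge structure of $Z'$ stays constant, so $Z'$ stays constant by infinitesimal Torelli \cite{Fl}. We obtain a local map $[\sigma]\mapsto[\sigma']$ with $[c_\sigma]=[c_{\sigma'}]$. By Lemma \ref{lem:cinj}, it is the restriction of a projective linear isomorphism $\lambda\colon|-K_Z|\to|-K_{Z'}|$.

Corresponding K3 surfaces are isomorphic. Hence $\lambda$ commutes with the two rational maps to the moduli space of polarized K3 surfaces with rational double points. A general point of the dual hypersurface $Z^\vee$ gives a nodal surface, so its image under $\lambda$ is a singular section. Therefore $\lambda(Z^\vee)=Z'^\vee$. By biduality, $\lambda$ is induced by an isomorphism $Z\to Z'$, and this carries $S$ to $S'$.
\end{proof}

\subsection{The cubic threefold}
The following lemma will give the generic Torelli theorem for cubic threefold pairs, which is \cite[Thm.~1.2]{AGG}. We give a direct proof.

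\begin{lem}\label{lem:cubic}
Let $Z=\{f=0\}$ be a smooth cubic threefold and let $S=Z\cap\{Q=0\}$ for a general quadric $Q$. If $(Z',S')$ is another such pair with $Z'\cong Z$ and with $S'\cong S$ as polarized surfaces, then $(Z',S')\cong(Z,S)$.
\end{lem}

\begin{proof}
After a projective transformation, $S'=S$ and $Z'=\{f+lQ=0\}$ with $l$ linear. So $\gamma^*f=f+lQ$ for some $\gamma\in\GL_5$. If $l\neq0$, then $[Q]\in\Pp^{14}$ is determined by $(\gamma,[l])$. We show that the pairs $(\gamma,[l])$ with $\gamma^*f\equiv f \pmod l$ depend on at most $13$ parameters.

There are four parameters for the hyperplane $\Pi=\{l=0\}$, and five for extending $\gamma|_\Pi$ to $\C^5$. A tangent vector to the space of possible maps $\gamma|_\Pi$ is a linear syzygy among the five quadrics $(\partial_if)\circ\gamma|_\Pi$. These quadrics have no common zero in $\Pp(\Pi)$, so after a linear change the first four form a regular sequence. A linear syzygy is then determined by its fifth coefficient. This gives at most four more parameters. Hence $l=0$ for general $Q$.
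\end{proof}

\subsection{The curve}\label{ss:curve}
Let $(S,\omega)$ be a K3 surface with $\Pic S=\Z h$, $h^2\geq4$. Let $V\subset|kh|$, $k\geq2$, be a small open set of smooth curves, with universal curve $\mathcal C\to V$.

\begin{prop}\label{prop:curve}
Let $\phi\colon V\to|kh|$ be holomorphic, and let $f\colon C\to\phi(C)$ be a holomorphic family of isomorphisms. Suppose that, for a constant $a\neq0$ and all tangent vectors $\xi$ to $V$,
\[
(\xi\lrcorner\,\omega)|_C=a\,f^*\bigl((d\phi(\xi)\lrcorner\,\omega)|_{\phi(C)}\bigr).
\]
Then $\phi$ is the identity.
\end{prop}

\begin{proof}
The hypothesis shows that $\phi$ is a local isomorphism. Let $\pi\colon\mathcal C\to S$ be the evaluation map and put $\pi'(C,y)=f(y)$. Both maps are submersions. The form $\beta=\pi^*\omega-a\pi'^*\omega$ is killed by vertical vectors, so it is pulled back from $V$.

Contract the identities $(\pi^*\omega)^2=(\pi^*\omega-\beta)^2=0$ with a vertical vector at $y\in C$. We obtain $\beta\wedge\operatorname{ev}_y=0$, where $\operatorname{ev}_y$ is evaluation at $y$ on $T_CV=H^0(K_C)$. These covectors span a space of dimension at least three, so $\beta=0$. Thus $\pi$ and $\pi'$ have locally the same fibres.

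In other words, $\phi$ takes the germ at $C$ of the hyperplane of curves through $y$ to the hyperplane of curves through $f(y)$. A general line through $C$ is the intersection of the hyperplanes attached to its base points. So $\phi$ takes lines to lines, and is therefore a projective transformation. The induced transformation of the dual space preserves $S$. As $S$ has no nontrivial automorphism, $\phi$ is the identity.
\end{proof}

\subsection{The datum}
\begin{prop}\label{prop:datum}
Let $p$ be a very general datum of principal type. Let $q$ be a smooth datum of a type in the same row, and suppose that there is a limit isomorphism $\psi$ from $p$ to $q$. Then, after exchanging $u$ and $v$ for $q$ if necessary, the types agree and
\[
(Z_0,Z_1,S,C)\cong(Z_0',Z_1',S',C'),
\]
where primes refer to $q$.
\end{prop}

\begin{proof}
The triples $(p,q,\psi)$ are parametrized by countably many complex manifolds. Since $p$ is very general, it is a regular value of each projection to $\cP$. So $q$ extends to a holomorphic function of $p$ for which $\psi$ remains a limit isomorphism.

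The form $\langle N\,\cdot\,,\cdot\rangle$ induces the intersection form on $T$, up to a fixed sign. Hence $\delta=\delta'$ and $S\cong S'$. In each row of \eqref{eq:table}, $\delta$ determines the type. The isomorphism $S\cong S'$ is unique.

By \eqref{eq:W2}, $\psi$ gives an isomorphism of principally polarized abelian varieties
\[
J(Z_0)\times J(Z_1)\times J(C)\cong J(Z_0')\times J(Z_1')\times J(C').
\]
In the order of the rows, the dimensions of the factors on either side are
\[
(30,0,51),\quad(20,0,49),\quad(20,5,28),\quad(20,20,13),\quad(14,14,17).
\]
The nonzero factors on the left are indecomposable. For $J(Z_i)$ this holds because $Z_i$ is very general and the monodromy of its family is Zariski dense in the symplectic group \cite{Be}. The decomposition into indecomposable factors is unique \cite[\S3]{CG}. So, after an exchange in the last two rows if necessary, $\psi$ takes each factor to the corresponding one. It therefore identifies the variations on $H^3(Z_i\setminus S)$ and $H^3(Z_i'\setminus S')$.

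If $s_i=1$, the map $\cP\to\Def(Z_i,S)$ is a submersion by the proof of Lemma \ref{lem:span}, and Proposition \ref{prop:index1} gives $(Z_i,S)\cong(Z_i',S')$. If $Z_i$ is $\Pp^3$ or a quadric, the pair is determined by $S$. If $Z_i$ is a cubic, then $Z_i\cong Z_i'$ by the Torelli theorem of Clemens and Griffiths \cite{CG}, and Lemma \ref{lem:cubic} applies.

Finally fix $G$ and vary $C$. The pair $(Z_0',S')$ stays constant, by infinitesimal Torelli for pairs. Identifying $S'$ with $S$, we get a map $\phi\colon C\mapsto C'$. These curves are not hyperelliptic. By the global and local Torelli theorems for curves, $\pm\psi$ on $H^1(C)$ is induced by a holomorphic family of isomorphisms $C\to C'$. Since $\psi$ matches the classes of $\Omega$ modulo $W_2$, equation \eqref{eq:curvederiv} gives the hypothesis of Proposition \ref{prop:curve}. Hence $C'=C$.
\end{proof}

\section{The generic Torelli theorem}\label{sec:Torelli}

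\begin{proof}[Proof of Theorem \ref{thm:main}]
The threefolds $X'$ form a bounded family, by Matsusaka's theorem. An isomorphism $\psi$ of polarized Hodge structures is an integral Hodge class of fixed norm in $H^3(X)^*\otimes H^3(X')$. By \cite{CDK}, the triples $(X,X',\psi)$ are parametrized by a scheme of finite type. The condition $X\not\cong X'$ is constructible. Suppose that the triples satisfying it dominate the moduli space of $X$.

Take data of the principal type. By Proposition \ref{prop:local}, $\cP\times\C$ dominates the moduli space of $X$. So some finite \'etale cover of a dense open subset of $\cP\times\C$ carries a family of such triples. Restrict it to $\{p\}\times\C$ for very general $p$, and choose a branch over $\tau=0$. We obtain families
\[
X_t=X_{p,t^e}\qquad\text{and}\qquad X_t'
\]
with an isomorphism $\psi$ of polarized integral variations, such that $X_t\not\cong X_t'$ for all small $t\neq0$.

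By Corollary \ref{cor:generic}(a), Theorem \ref{thm:limit} applies in full to $X_t'$. After a base change, $X_t'\cong X_{q_t,\tau_t}$ with $q_0$ smooth. If $\tau_t$ vanishes to order $e'$, then $e\psi N=e'N\psi$. By \eqref{eq:prim} we have $e=e'$, so $\psi$ is a limit isomorphism from $p$ to $q_0$. Proposition \ref{prop:datum} now identifies the two quadruples $(Z_0,Z_1,S,C)$.

We change coordinates so that $q_0=p$. Write $p=(G,P)$ and $q_t=(G_t,P_t)$. After a linear change of $x$, the identification is the identity on $S$. On the rings of $Z_0$ and $Z_1$ it is then induced by scaling $u,v$ and by a substitution $x\mapsto x+\alpha u+\alpha'v$, with $\alpha=0$ if $s_0>1$ and $\alpha'=0$ if $s_1>1$. Apply this substitution to the whole arc, change the generators $G_t$, and rescale $\tau_t$. This gives
\[
G_0=G+uv\,G'',\qquad P_0\equiv P+u\phi+v\chi\pmod G
\]
for suitable weighted forms $G'',\phi,\chi$. Subtracting $(uv-\tau_tP_t)G''$ from $G_t$, we may assume that $G_0=G$. Subtracting multiples of $G_t$, we may write $P_t=P_t'+u\phi+v\chi$ with $P_0'=P$. The last equation of $X_t'$ then reads
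\[
(u-\tau_t\chi)(v-\tau_t\phi)=\tau_t(P_t'+\tau_t\phi\chi).
\]
Taking the two factors on the left as new variables, we obtain $q_0=p$.

Both arcs now pass through $(p,0)$, and $\psi$ is a limit automorphism of $p$. By Corollary \ref{cor:generic}(b) it equals $\pm(1+kN)$. Proposition \ref{prop:local} gives $X_t\cong X_t'$ for small $t\ne0$, a contradiction.
\end{proof}

\end{document}
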